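\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}

\title[Positive solutions without a decay rate]{Positive solutions of nonlinear Schr\"odinger equations with anisotropic potentials of arbitrarily slow decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $-\Delta u+V(x)u=u^p$ in $\R^N$, where $N\ge2$, $p$ is subcritical, and $V$ is uniformly positive with a limit $V_\infty$ at infinity. We prove that a positive solution in $H^1(\R^N)$ exists if, near infinity, $V$ is nonconstant and
\[
|x||D^2V|+|x|^2|D^3V|\le C|\nabla V|.
\]
There are infinitely many if moreover $V>V_\infty$ near infinity. No rate of convergence, symmetry or smallness is assumed. The multiplicity theorem also covers $V=V_\infty+a(x/|x|)|x|^{-m}$ for every smooth $a>0$ and every $m>0$, and the number of solutions grows faster than any power of the energy. The bumps of the solutions lie along a net which is kept taut by many hanging chains of bumps.
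\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

This paper is about the problem
\begin{equation}\label{P}
-\Delta u+V(x)u=u^p\ \text{ in }\R^N,\qquad u>0,\qquad u\in H^1(\R^N).
\end{equation}
Its solutions are profiles of standing waves of the focusing nonlinear Schr\"odinger equation. They are the nontrivial critical points of
\[
\mathcal E(u)=\frac12\int_{\R^N}\big(|\nabla u|^2+Vu^2\big)-\frac1{p+1}\int_{\R^N}u_+^{p+1}.
\]
We always assume that $N\ge2$, $p>1$, $(N-2)p<N+2$, and
\begin{equation}\label{V}
V\text{ is locally H\"older continuous},\quad \inf V>0,\quad \lim_{|x|\to\infty}V(x)=V_\infty<\infty .
\end{equation}
Let $\mathcal S_V$ be the set of solutions of \eqref{P}.

If $V\le V_\infty$, concentration compactness gives a ground state \cite{Li}. If $V\ge V_\infty$ and $V\not\equiv V_\infty$, there is no ground state. The topological methods of Bahri--Li \cite{BLi} and Bahri--Lions \cite{BL} find a solution of higher energy, but they need the coefficients to converge exponentially fast.

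Slow convergence from above is expected to produce many solutions. Wei and Yan \cite{WY} proved that $\mathcal S_V$ is infinite if $V$ is radial and
\begin{equation}\label{WY}
V(x)=V_\infty+a|x|^{-m}+O(|x|^{-m-\sigma}),\qquad a>0,\ m>1,\ \sigma>0,
\end{equation}
and they conjectured that symmetry is unnecessary. Cerami, Passaseo and Solimini \cite{CPS} and Ao and Wei \cite{AW} removed symmetry when $V-V_\infty$ is small on all of $\R^N$. Without smallness, del Pino, Wei and Yao \cite{dPWY} treated \eqref{WY} for $N=2$, $\min\{1,\frac{p-1}2\}m>2$ and $\sigma>2$. Another planar result with polynomial decay is in \cite{DS}. Recently He, Liu, Wang and Wu \cite[Theorem 1.3]{HLWW} extended the theorem of \cite{dPWY} to $N\ge3$, under the same conditions on $m$ and $\sigma$. Molle and Passaseo \cite{MP} allow any decay slower than exponential, but they require the oscillation of $V$ on the sphere $|x|=r$ to be exponentially small in $r$.

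The following two questions are raised in \cite[Section 7]{dPWY}.

\begin{question}\label{q1}
Is $\mathcal S_V$ infinite when the constant $a$ in \eqref{WY} is replaced by a positive smooth function of $x/|x|$?
\end{question}

\begin{question}\label{q2}
Does \eqref{V} alone imply $\mathcal S_V\ne\emptyset$?
\end{question}

We give a positive answer to both when $V$ is regular at infinity, whatever its rate of decay. We say that $V$ satisfies (T) if there are a positive function $\omega(r)$, constants $C_0,\Lambda>1$ and a decomposition $V=V_0+V_1$ with $V_0\in C^{N+1}$ such that, for large $r$ and $|x|$,
\begin{enumerate}[(T1)]
\item $\omega(r')\le C_0\,\omega(r)$ if $r/2\le r'\le2r$;
\item $|D^kV_0(x)|\le C_0\,\omega(|x|)|x|^{-k}$ for $1\le k\le N+1$;
\item $V_0(x)-V_0(y)\ge\omega(|x|)$ if $|y|\ge\Lambda|x|$;
\item $\sup_{|y-x|\le1}|V_1(y)-V_1(x)|=o\big(\omega(|x|)/|x|\big)$ as $|x|\to\infty$.
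\end{enumerate}
Thus $\omega(r)$ measures both the variation of $V$ at scale $r$ and its decrease from that scale to the next. Let $\mathcal N(E)$ be the number of solutions of \eqref{P} with $\mathcal E(u)\le E$, where solutions that differ by an isometry of $\R^N$ are counted once.

\begin{theorem}\label{thm1}
Suppose that $V$ satisfies \eqref{V} and {\rm(T)}. Then \eqref{P} has infinitely many solutions, with unbounded energies. Moreover, $\mathcal N(E)/E^\alpha\to\infty$ as $E\to\infty$, for every $\alpha>0$.
\end{theorem}

\begin{theorem}\label{thm2}
Suppose that $V$ satisfies \eqref{V}, and that in the exterior of some ball $V$ is nonconstant, of class $C^3$, and
\begin{equation}\label{reg}
|x||D^2V(x)|+|x|^2|D^3V(x)|\le C|\nabla V(x)|.
\end{equation}
Then $\mathcal S_V\neq\emptyset$. If $V>V_\infty$ near infinity, the conclusions of Theorem \ref{thm1} hold.
\end{theorem}

Here are two classes of examples.

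(a) Let $m>0$ be arbitrary. Suppose that $A\ge c|x|^{-m}$ with $c>0$, and that $|D^kA|\le C|x|^{-m-k}$ for $0\le k\le N+1$. Then $V=V_\infty+A+V_1$ satisfies (T), with $\omega=\frac c2r^{-m}$, if either $V_1$ or $\nabla V_1$ is $o(|x|^{-m-1})$. Taking $A=a(x/|x|)|x|^{-m}$, we answer Question \ref{q1} for all $N\ge2$, all subcritical $p$ and all $m>0$, provided that $\sigma>1$ or that the expansion holds in the $C^1$ sense. This contains the multiplicity statements for \eqref{P} in \cite{dPWY,HLWW}.

(b) Let $\mathsf n(x)$ be any positive smooth function on $\R^N\setminus\{0\}$ which is homogeneous of degree one. Both theorems apply if, near infinity, $V-V_\infty$ equals $1/\log\log\mathsf n(x)$, or $\sum_j2^{-j}\mathsf n(x)^{-m_j}$ with $m_j\downarrow0$. The last function can be made to decay more slowly than any prescribed rate.

We do not settle the two questions for potentials with no regularity at infinity; see Section \ref{sec7}.

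Our proof places the bumps along a network. Sign-changing solutions of the autonomous equation were built on networks by Ao, Musso, Pacard and Wei \cite{AMPW}, and a theory of this kind was suggested in \cite{dPWY} as a route to Question \ref{q1}. From \cite{AMPW} we take the idea of replacing each vertex by a small subnetwork. From \cite{dPWY} we take the idea of treating rotations by compactness. Positive bumps only attract one another, so the potential has to hold our network open. The main task is to find a suitable network for every potential.

We use the following conventions.
\begin{itemize}
\item Everything depends on a sequence $R=R_n\to\infty$. The index $n$ is omitted, and $o(1)$ refers to $n\to\infty$.
\item The letters $c$ and $C$ denote positive constants independent of $n$.
\item Angles are measured in degrees.
\end{itemize}

\section{Description of the construction}

By scaling we assume that $V_\infty=1$. Let $w$ be the positive radial solution of $-\Delta w+w=w^p$ in $H^1(\R^N)$, and let $I_0$ be its energy. Put
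\[
\omega=\omega(R),\qquad d=\log\frac1\omega,\qquad m_0=\frac{\omega}{2R}\int_{\R^N}w^2 .
\]
By (T1), (T3) and (T4), $(1-o(1))\omega\le V(Re_1)-V(\Lambda Re_1)\to0$. By (T1), $\omega\ge R^{-C}$. Hence $d\to\infty$ and $d=O(\log R)$.

\begin{theorem}\label{thm3}
Assume \eqref{V} and {\rm(T)}. Let $\alpha>0$ and $R=R_n\to\infty$. Along a subsequence, \eqref{P} has at least $R^\alpha$ pairwise non-congruent solutions of the form
\begin{equation}\label{form}
u=\sum_{i=1}^Kw(\cdot-Q_i)+o(1)\ \text{ in }L^\infty(\R^N),\qquad \mathcal E(u)=K(I_0+o(1)),
\end{equation}
where $cR\le|Q_i|\le CR$ and $cR/d\le K\le CR/d$.
\end{theorem}

These energies tend to infinity and are smaller than $R$. Since $\alpha$ and the sequence are arbitrary, Theorem \ref{thm1} follows.

We explain the proof informally. At scale $R$ the potential is close to a constant plus $\omega W(x/R)$, for a function $W$ on $\R^N\setminus\{0\}$. A bump at $Q$ feels the force $-m_0\nabla W(Q/R)$, which we regard as its weight. Two bumps at distance $s$ attract each other with a force of about $e^{-s}$. A chain of bumps is therefore a heavy string. It is almost inextensible, because a small relative change in the spacing changes the tension by a large factor.

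We arrange such chains along the edges of a finite net, and near some vertices we hang many short chains with free ends, called \emph{columns}. When the columns are much heavier than the edges, we are left with a net of weightless strings carrying point weights in the potential $W$. These weights are at our disposal, and this freedom replaces symmetry.

\medskip
\noindent\textbf{Step 1: Reduction to the positions of the bumps} (Section \ref{sec4}). The errors in the interaction forces may be far larger than the weight of a bump. We use the stress tensor to write them as forces that obey the law of action and reaction exactly. They then only need to be small compared with the tension. This is why no condition on $p$ or on the decay rate appears.

\medskip
\noindent\textbf{Step 2: Solving the limit problem} (Section \ref{sec5}). We find a rigid net in equilibrium which is nondegenerate up to the symmetries of $W$. We then modify its vertices so that all angles exceed $60^\circ$. This ensures that only consecutive bumps interact to leading order.

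\medskip
\noindent\textbf{Step 3: Solving the reduced problem} (Section \ref{sec6}). We describe a box of configurations around the net and compute the sign of the normal derivative of the reduced energy on each face. These signs force a critical point.

\section{Preliminaries}

The first lemma is classical; see \cite{GNN,K} and \cite[Appendix C]{NT}.

\begin{lemma}\label{lemw}
As $r\to\infty$, both $w(r)$ and $-w'(r)$ are asymptotic to a positive multiple of $r^{-(N-1)/2}e^{-r}$. The bounded solutions of $-\Delta\phi+\phi-pw^{p-1}\phi=0$ are the linear combinations of $\partial_1w,\dots,\partial_Nw$.
\end{lemma}

Let $\widetilde V$ be the convolution of $V$ with a fixed radial mollifier supported in the unit ball.

\begin{lemma}\label{lemW}
Along a subsequence there is $W\in C^N(\R^N\setminus\{0\})$ such that
\begin{equation}\label{blow}
V(x)-\widetilde V(x)=o(\omega/R),\qquad \nabla\widetilde V(x)=\frac\omega R\big(\nabla W(x/R)+o(1)\big),
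\end{equation}
uniformly for $x/R$ in compact subsets of $\R^N\setminus\{0\}$. There is a positive function $\varpi$, which satisfies {\rm(T1)} for all $r>0$, such that
\begin{gather}
|D^kW(x)|\le C_0\varpi(|x|)|x|^{-k}\quad\text{for }k=1,2,\label{W1}\\
W(x)-W(y)\ge\varpi(|x|)\quad\text{if }|y|\ge\Lambda|x|.\label{W2}
\end{gather}
The range of $W$ is an open interval in which the regular values are dense. For $t$ in this interval, $\{W\ge t\}\cup\{0\}$ is a compact neighbourhood of $0$.
\end{lemma}

\begin{proof}
By (T1) and (T2), a subsequence of $(V_0(Rx)-V_0(Re_1))/\omega$ converges in $C^N_{\rm loc}(\R^N\setminus\{0\})$ to a function $W$. Together with (T4), this gives \eqref{blow}. Take $\varpi(r)=\liminf_n\omega(Rr)/\omega(R)$. Then \eqref{W1} and \eqref{W2} follow from (T2) and (T3). The remaining claims follow from \eqref{W2} and Sard's theorem.
\end{proof}

This use of Sard's theorem is the only place where (T2) is needed for $k>3$. Everywhere else $W\in C^2$ suffices.

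The next lemma is a form of Wa\.zewski's retract principle \cite{Wa}.

\begin{lemma}\label{lembox}
Let $H$ be a compact manifold without boundary. Let
\[
B_\pm=\{z\in E_\pm:\ |\pi z|\le1\text{ for all }\pi\in\mathcal P_\pm\}
\]
be compact subsets of Euclidean spaces $E_\pm$, where $\mathcal P_\pm$ are finite families of linear maps into Euclidean spaces. Let $J(h,z_+,z_-)$ be of class $C^1$ near $H\times B_+\times B_-$. Assume that on this set
\[
\pm\,\pi z_\pm\cdot\pi\nabla_{z_\pm}J>0\quad\text{whenever }\pi\in\mathcal P_\pm\text{ and }|\pi z_\pm|=1.
\]
Then $J$ has a critical point in $H\times B_+\times B_-$.
\end{lemma}

\begin{proof}
Suppose not. Approximate $-\nabla J$ by a smooth vector field along which $J$ decreases at a definite rate. We may take it to point strictly inward on all faces of $B_+$ and strictly outward on all faces of $B_-$. Every orbit leaves the box, and it does so at the first time when $z_-\in\partial B_-$. By transversality this time depends continuously on the initial point. Following the orbits that start in $\{h\}\times\{0\}\times B_-$, we obtain a retraction of $B_-$ onto $\partial B_-$. This is impossible.
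\end{proof}

\section{The Lyapunov--Schmidt reduction}\label{sec4}

Consider points $Q=(Q_1,\dots,Q_K)$, numbers $d_1,\dots,d_K$, and a connected graph on $\{1,\dots,K\}$, whose edges we call \emph{links}. A family of such configurations is \emph{admissible} if the following conditions hold uniformly, for some fixed $\theta>0$.
\begin{enumerate}[(C1)]
\item $cR\le|Q_i|\le CR$ and $d\le d_i\le\log(1/m_0)$.
\item $|Q_i-Q_j|=(1+o(1))d_i$ if $j$ is linked to $i$, and $|Q_i-Q_j|\ge(1+\theta)d_i$ for all other $j\ne i$.
\item Any two points $Q_i,Q_j$ are joined by a path of links of total length at most $C|Q_i-Q_j|$.
\end{enumerate}
By (C2), $d_i/d_j\to1$ for linked pairs. Summing along the path in (C3), we get
\begin{equation}\label{slow}
|d_i-d_j|=o(1)|Q_i-Q_j|\quad\text{for all }i,j.
\end{equation}
For an oriented link $\ell=(i,j)$ write $q_\ell=Q_j-Q_i$ and $s_\ell=|q_\ell|$. Put
\[
\epsilon=d^{-1/2}+\sup_{|x|\ge\sqrt R}|V(x)-1|^{1/2}=o(1).
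\]

\begin{proposition}\label{propJ}
For large $n$ there is a $C^1$ function $J(Q)$, defined near the admissible configurations, whose critical points give solutions of \eqref{P} satisfying \eqref{form}. Its differential is
\begin{equation}\label{dJ}
\mathrm dJ=\sum_\ell\big(f_\ell\,\mathrm ds_\ell+r_\ell\cdot\mathrm dq_\ell\big)+m_0\sum_i\big(\nabla W(Q_i/R)+o(1)\big)\cdot\mathrm dQ_i,
\end{equation}
where $f_\ell=e^{-(1+o(\epsilon))s_\ell}$ and $|r_\ell|\le e^{-(1+\vartheta)s_\ell}$ for a fixed $\vartheta>0$.
\end{proposition}

We prove this in the rest of the section. Set $w_\mu(x)=\mu^{1/(p-1)}w(\sqrt\mu\,x)$ and
\[
\mu_i=\widetilde V(Q_i),\qquad w_i=w_{\mu_i}(\cdot-Q_i),\qquad U=\sum_iw_i .
\]
Let $Z=\chi\nabla w$, where $0\le\chi\in C_c^\infty(B_1)$ is radial and nonzero, and let $Z_i=Z(\cdot-Q_i)$. Then $\int Z\otimes\nabla w=c_0I$ with $c_0>0$. Fix
\[
0<\eta<\min\Big\{\frac12,\ p-1,\ \sqrt{\inf V}\Big\},\qquad \frac12<\beta<\min\Big\{1,\frac{p-\eta}2\Big\},
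\]
and define
\[
\Gamma(x)=\sum_ie^{-\beta d_i-\eta|x-Q_i|},\qquad \|h\|_*=\|h/\Gamma\|_\infty .
\]

Let $\Omega_i$ be the Voronoi cell of $Q_i$. For $x\in\Omega_i$ write $r=|x-Q_i|$. Then $|x-Q_j|\ge(1-o(1))\max\{r,d_i-r\}$ and $|Q_i-Q_j|\le2|x-Q_j|$ for $j\ne i$. A ball of radius $t\ge1$ contains at most $Ct^N$ of the points. Using \eqref{slow}, we obtain on $\Omega_i$, for every fixed $\gamma<1$,
\begin{equation}\label{sum}
\begin{gathered}
U+|\nabla U|\le Ce^{-\gamma r},\qquad \Gamma\le Ce^{-\beta d_i-\eta r/2},\\
\sum_{j\ne i}(w_j+|\nabla w_j|)\le Ce^{-\gamma\max\{r,\,d_i-r\}}.
\end{gathered}
\end{equation}
In the same way, $e^{\beta d_i}\Gamma(x+Q_i)\to e^{-\eta|x|}$ locally uniformly.

\subsection{Linear analysis}
Let $\mathcal L=-\Delta+V-pU^{p-1}$. The following lemma is a variant of the linear theory in \cite[Section 4]{dPWY}.

\begin{lemma}\label{lemlin}
Let $n$ be large, $\|h\|_*<\infty$ and $b_i\in\R^N$. There are unique $\phi\in H^2(\R^N)$ and $c_i\in\R^N$ such that
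\[
\mathcal L\phi=h+\sum_ic_i\cdot Z_i,\qquad \int\phi Z_i=b_i\quad\text{for all }i.
\]
They satisfy
$\|\phi\|_*+\max_ie^{\beta d_i}|c_i|\le C\big(\|h\|_*+\max_ie^{\beta d_i}|b_i|\big)$.
\end{lemma}

\begin{proof}
The problem is Fredholm of index zero, so it suffices to prove the estimate. By \eqref{sum} there is a fixed $r_1>1$ such that $V-\eta^2-pU^{p-1}\ge c$ outside $B=\bigcup_iB_{r_1}(Q_i)$. There $\mathcal L\Gamma\ge c\Gamma$. Since $\phi$ is continuous and tends to zero at infinity, the maximum principle gives
\begin{equation}\label{mp}
\|\phi\|_*\le C\|h\|_*+\sup_B|\phi|/\Gamma .
\end{equation}

If the estimate fails, there is a sequence along which its left side is $1$ and its right side tends to $0$. For any choice of $i=i_n$, a subsequence of $e^{\beta d_i}(\phi(\cdot+Q_i),c_i)$ converges locally uniformly to a pair $(\phi_\infty,c_\infty)$ with $|\phi_\infty|\le e^{-\eta|x|}$ and
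\[
-\Delta\phi_\infty+\phi_\infty-pw^{p-1}\phi_\infty=c_\infty\cdot Z,\qquad \int\phi_\infty Z=0.
\]
Testing with $\nabla w$ gives $c_\infty=0$, and then $\phi_\infty=0$ by Lemma \ref{lemw}. Hence $\max_ie^{\beta d_i}|c_i|\to0$ and $\sup_B|\phi|/\Gamma\to0$. With \eqref{mp}, this is a contradiction.
\end{proof}

\subsection{Nonlinear analysis}
We look for $u=U+\phi$ such that
\begin{equation}\label{proj}
-\Delta u+Vu-u_+^p=\sum_ic_i\cdot Z_i,\qquad \int uZ_i=0\quad\text{for all }i.
\end{equation}
The error of $U$ is $\sum_i(V-\mu_i)w_i-(U^p-\sum_iw_i^p)$. We use \eqref{blow} where $|x-Q_i|\le\sqrt R$, and the decay of $w$ elsewhere, to get
\[
|V-\mu_i|w_i\le Cm_0e^{-|x-Q_i|/2}\le Ce^{-d_i-|x-Q_i|/2}.
\]
On $\Omega_i$, by \eqref{sum},
\[
0\le U^p-\sum_jw_j^p\le pU^{p-1}(U-w_i)\le Ce^{-\eta r}e^{-\min\{\gamma,(\gamma p-\eta)/2\}d_i}
\]
for $\gamma$ near $1$. So the error is $o(1)$ in the norm $\|\cdot\|_*$. Since $\int w_iZ_i=0$, we also have $\int UZ_i=o(e^{-\beta d_i})$.

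As $\|\Gamma\|_\infty\to0$, the map $\phi\mapsto(U+\phi)_+^p-U^p-pU^{p-1}\phi$ has Lipschitz constant $o(1)$ on the ball $\|\phi\|_*\le1$. By Lemma \ref{lemlin} and the contraction principle, \eqref{proj} has a unique solution $u=u_Q$ with $\phi$ in this ball. It satisfies $\|\phi\|_*=o(1)$, and interior estimates give $|\nabla\phi|\le C\Gamma$. The weighted space does not depend on $Q$, up to equivalence of norms. The implicit function theorem therefore shows that $Q\mapsto u_Q\in H^1$ is of class $C^1$.

Define $J(Q)=\mathcal E(u_Q)$. Differentiating the constraints in \eqref{proj}, we find
\begin{equation}\label{grad}
\nabla_{Q_i}J=-\int(c_i\cdot Z_i)\nabla u=-(c_0I+o(1))c_i .
\end{equation}
At a critical point of $J$ all the $c_i$ vanish, and $u>0$ by the maximum principle. Then $\mathcal E(u)=(\frac12-\frac1{p+1})\int u^{p+1}$, and \eqref{form} follows from \eqref{sum}.

\subsection{Projections}
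The stress tensor
\[
T=\nabla u\otimes\nabla u-e(u)I,\qquad e(u)=\frac12|\nabla u|^2+\frac12\widetilde Vu^2-\frac{u_+^{p+1}}{p+1},
\]
satisfies $\operatorname{div}T=-\sum_i(c_i\cdot Z_i)\nabla u+(V-\widetilde V)u\nabla u-\frac12u^2\nabla\widetilde V$. We integrate over $\Omega_i$ and use \eqref{grad}:
\begin{equation}\label{flux}
\nabla_{Q_i}J=\sum_{j\ne i}F_{ij}+\int_{\Omega_i}\Big(\frac12u^2\nabla\widetilde V-(V-\widetilde V)u\nabla u\Big).
\end{equation}
Here $F_{ij}=\int_{\Omega_i\cap\Omega_j}T\nu_{ij}=-F_{ji}$, and $\nu_{ij}$ is the unit vector from $Q_i$ to $Q_j$. By \eqref{blow} and \eqref{sum}, the integral over $\Omega_i$ is $m_0(\nabla W(Q_i/R)+o(1))$. The region $r\ge\sqrt R$ contributes only $O(e^{-c\sqrt R})=o(m_0)$ to it.

For a link $\ell=(i,j)$, let $D_\ell$ be the disc of radius $d_i/10$ in the bisecting hyperplane, centred at the midpoint. By (C2), its points are within $0.51d_i$ of $Q_i$ and $Q_j$, and at least $0.76d_i$ from all other bumps. So $D_\ell\subset\Omega_i\cap\Omega_j$.

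On the part of $\partial\Omega_i$ outside these discs, (C2) gives $r\ge(\frac12+c)d_i$. There, for $\gamma$ near $1$ and a small fixed $\vartheta$,
\[
|T|\le C\big(e^{-2\gamma r}+e^{-2\beta d_i-\eta r}\big)\le Ce^{-(1+2\vartheta)d_i-4\vartheta r}.
\]
Since $2r\ge|Q_i-Q_j|$ on $\Omega_i\cap\Omega_j$, this part contributes to $F_{ij}$ at most
\begin{equation}\label{small}
Ce^{-(1+2\vartheta)d_i-\vartheta|Q_i-Q_j|}.
\end{equation}

On $D_\ell$ we compare $u$ with $\bar u=w_{\mu_i}(\cdot-Q_i)+w_{\mu_i}(\cdot-Q_j)$. We have $|\mu_i-\mu_j|\le Cd_ie^{-d_i}$ and $\beta>\frac12$. Hence, for small $\vartheta$,
\[
|u-\bar u|+|\nabla(u-\bar u)|\le Ce^{-(\frac12+3\vartheta)d_i},\qquad \bar u+|\nabla\bar u|\le e^{-(\frac12-o(1))d_i}.
\]
By symmetry $\nu_{ij}\cdot\nabla\bar u=0$ on $D_\ell$. Therefore $\int_{D_\ell}T\nu_{ij}$ equals $-f_\ell\nu_{ij}$ up to an error bounded by \eqref{small} (after decreasing $\vartheta$), where $f_\ell=\int_{D_\ell}e(u)$. By Lemma \ref{lemw},
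\[
\log f_\ell=-\sqrt{\mu_i}\,s_\ell+O(\log s_\ell)=-(1+o(\epsilon))s_\ell .
\]

The fluxes contribute $\sum_{i<j}F_{ij}\cdot(\mathrm dQ_i-\mathrm dQ_j)$ to $\mathrm dJ$. Their main parts give $\sum_\ell f_\ell\,\mathrm ds_\ell$. In each remainder we write $\mathrm dQ_i-\mathrm dQ_j$ as a sum of terms $\pm\mathrm dq_\ell$ along the path in (C3), and we collect the coefficients of $\mathrm dq_\ell$ in $r_\ell$. Suppose that the path of a pair with $|Q_i-Q_j|\in[t,t+1]$ contains $\ell$. Then both points are within $Ct$ of $\ell$, so there are at most $Ct^{2N}$ such pairs. For them, $d_i\ge(1-o(1))s_\ell-o(t)$ by \eqref{slow}. Summing \eqref{small} over $t$ gives $|r_\ell|\le e^{-(1+\vartheta)s_\ell}$. This proves Proposition \ref{propJ}.

\section{The limit problem}\label{sec5}

A \emph{net} is a finite connected graph with vertices at distinct points $x_a\in\R^N$, together with tensions $\sigma_e>0$ on the edges and weights $\lambda_a\ge0$ on the vertices, such that
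\begin{equation}\label{eq}
\sum_{b\sim a}\sigma_{ab}\frac{x_b-x_a}{|x_b-x_a|}+G_a=0\quad\text{for every }a .
\end{equation}
The terms of the sum are the \emph{edge forces} at $a$. If $\lambda_a>0$, the vertex is \emph{loaded}. We then require that $x_a\ne0$ and that the load $G_a=-\lambda_a\nabla W(x_a)$ be nonzero. Otherwise $G_a=0$.

Let $L_e(x)$ be the length of the edge $e$, and let $\Phi(x)=\sum_a\lambda_aW(x_a)$. Then \eqref{eq} says that $\mathrm d\Phi+\sum_e\sigma_e\,\mathrm dL_e=0$. A net is \emph{embedded} if its edges avoid the origin and meet only at common endpoints.

Let $\mathfrak g$ be the Lie algebra of Killing fields of $\R^N$, acting on functions as derivations. Let $\mathfrak h=\{\xi\in\mathfrak g:\xi W\equiv0\}$. Lemma \ref{lemweights} below shows that $\mathfrak h$ is the Lie algebra of the compact group
\[
H=\{h\in SO(N):W\circ h=W\}.
\]
The aim of this section is the following result.

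\begin{proposition}\label{propnet}
There is an embedded net $x^0$, with edge lengths $L^0$, which has the following properties.
\begin{enumerate}[(i)]
\item Any two edges at a vertex make an angle larger than $60^\circ$.
\item A loaded vertex $a$ has exactly two edges. Each of them makes an angle in $(62^\circ,118^\circ)$ with $G_a$ and has tension larger than $10^3|G_a|$.
\item There is a smooth map $X(y,L)$, $y=(y_+,y_-)$, defined near $(0,L^0)$, with $X(0,L^0)=x^0$ and $L_e(X(y,L))=L_e$. The map $(h,y,L)\mapsto hX(y,L)$, $h\in H$, is a local diffeomorphism into the space of all positions of the vertices. The function $\varphi=\Phi\circ X$ satisfies
\[
\partial_{L_e}\varphi(0,L^0)=-\sigma_e,\qquad \nabla_y\varphi(y,L^0)=(y_+,-y_-)+o(|y|)\ \text{ as }y\to0.
\]
\end{enumerate}
\end{proposition}

\subsection{Choice of the weights}
Let $\mathcal O=\{x\ne0:\nabla W(x)\ne0\}$. A finitely supported signed measure $\lambda$ on $\mathcal O$ is \emph{balanced} if $\int\xi W\,d\lambda=0$ for all $\xi\in\mathfrak g$. The weights of a net are balanced, because Killing fields preserve lengths. For balanced $\lambda$, the form
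\[
B_\lambda(\xi,\xi')=\int\xi\xi'W\,d\lambda
\]
is symmetric, and its kernel contains $\mathfrak h$. It is the Hessian at the identity of the function $g\mapsto\int W\circ g\,d\lambda$ on the group of rigid motions.

\begin{lemma}\label{lemweights}
Every $\xi\in\mathfrak h$ vanishes at $0$. There is a balanced $\lambda_*$ with $\ker B_{\lambda_*}=\mathfrak h$.
\end{lemma}

\begin{proof}
Let $\xi\in\mathfrak g$ with $\xi(0)\ne0$, and take a unit vector $v\perp\xi(0)$. For small $r$, the orbit of $\xi$ through $rv$ is $\gamma(t)=rv+t\xi(0)+O(r^2)$ for $|t|\le t_0=2\Lambda r/|\xi(0)|$. It stays in an annulus $A_r=\{r/2\le|x|\le Cr\}$. By \eqref{W2}, $W(\gamma(0))-W(\gamma(\pm t_0))\ge\varpi(r)$. Hence
\begin{equation}\label{lower}
\sup_{A_r}|\xi W|\ge c\,\varpi(r)/r,\qquad \sup_{A_r}|\xi^2W|\ge c\,\varpi(r)/r^2 .
\end{equation}
In particular $\xi\notin\mathfrak h$.

Now choose a balanced $\lambda_*$ for which $B_{\lambda_*}$ has maximal rank. Let $E$ be a complement of its kernel, and let $\xi\neq0$ be in the kernel. For any balanced $\lambda$, the determinant of $B_{\lambda_*+s\lambda}$ on $E\oplus\R\xi$ is $sB_\lambda(\xi,\xi)\det(B_{\lambda_*}|_E)+O(s^2)$. By maximality, $\int\xi^2W\,d\lambda=0$ for all balanced $\lambda$. By linear algebra there is $\zeta\in\mathfrak g$ such that
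\[
\xi^2W=\zeta W
\]
on $\mathcal O$. The identity holds on all of $\R^N\setminus\{0\}$, since $W$ is locally constant outside the closure of $\mathcal O$.

By \eqref{W1}, $|\zeta W|\le C\varpi(r)/r$ on $A_r$. Letting $r\to0$ in \eqref{lower}, we see that $\xi(0)=0$. Then $|\xi^2W|\le C\varpi(r)$ on $A_r$, and \eqref{lower} applied to $\zeta$ gives $\zeta(0)=0$. So both fields are rotations about $0$. On every sphere centred at $0$,
\[
\int(\xi W)^2=-\int W\,\xi^2W=-\int W\,\zeta W=0 .
\]
Thus $\xi\in\mathfrak h$.
\end{proof}

\subsection{A rigid net}
We call a net \emph{rigid} if its vertices affinely span $\R^N$ and every displacement annihilated by all the $\mathrm dL_e$ comes from a Killing field.

\begin{lemma}\label{lemrigid}
There is a rigid embedded net with $\ker B_\lambda=\mathfrak h$, and with at least four edges at each vertex, which has the following property. At each loaded vertex $a$ there are two edge forces $F_\pm$ such that
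\begin{enumerate}[(i)]
\item $F_+$ and $F_-$ lie in a plane containing $G_a$, on opposite sides of $G_a$, and make angles in $(90^\circ,91^\circ)$ with it;
\item $|F_\pm|<|G_a|/10$, and no edge at $a$ has the direction of $G_a+F_++F_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with complete graphs on finite sets $S$ which affinely span $\R^N$. Such a graph is rigid. Indeed, a simplex is rigid, and the velocity of any further point is determined by the rates of change of its distances to the vertices of the simplex. By duality we get the following fact.

\smallskip
(R) Any system of forces on $S$ which does no work on Killing fields can be balanced by tensions of either sign. They are bounded by a constant times the forces, and the constant is uniform under small displacements of $S$.
\smallskip

We can also add vertices.

\smallskip
(A) Consider a net on the complete graph on $S$, with weights $\lambda$. Let $\lambda'\ge0$ be balanced and carried by a finite set $Y$ in the interior of the convex hull of $S$. Then for small $\ve>0$ there is a net on the complete graph on $S\cup Y$ with weights $\lambda+\ve\lambda'$, in which the new edges have tensions $O(\ve)$.
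\smallskip

To prove (A), give the tension $\ve$ to the edges within $Y\setminus S$. Each point of $Y\setminus S$ can then be balanced by strictly positive tensions $O(\ve)$ on its edges to $S$. The resulting forces on $S$ are $O(\ve)$ and do no work on Killing fields, so (R) applies.

\emph{Step 1.} The functionals $\xi\mapsto\xi W(x)$, $x\in\mathcal O$, span $\mathfrak h^\perp$. Choose a finite set $Y_0\subset\mathcal O$ which contains the support of $\lambda_*$ and whose functionals span $\mathfrak h^\perp$. Choose regular values $t<t'$ in the range of $W$ with $Y_0\subset\Omega=\{t<W<t'\}$. Since Killing fields are divergence free, $\int\psi(W)\,\xi W\,dx=0$ for any continuous $\psi$ which is positive on $(t,t')$ and zero elsewhere. So $\xi W\ge0$ on $\Omega$ implies $\xi W=0$ on $\Omega$. The convex cone generated by the functionals of the points of $\Omega\cap\mathcal O$ is therefore a linear space. It follows that $Y_0$ lies in a finite set $Y\subset\Omega\cap\mathcal O$ which carries a strictly positive balanced measure $\lambda_1$.

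\emph{Step 2.} Let $D=\{W\ge t\}\cup\{0\}$. This is a compact domain with $C^2$ boundary. Given $r>0$, cover $D$ by $k$ sets of diameter at most $r/2$, and fix $s$ with $2^s>k$. Let $S$ minimize
\[
\sum_{a<b}|x_a-x_b|^{-s}
\]
among subsets of $D$ with $k+1$ points. Two points of $S$ are within $r/2$ of each other. If some point of $D$ were at distance at least $r$ from $S$, moving one of these two points there would lower the sum. So $S$ is $r$-dense in $D$.

The Lagrange conditions for $S$ are exactly \eqref{eq}, with $\sigma_{ab}=s|x_a-x_b|^{-s-1}$ and with weights $\lambda_0\ge0$ supported on $S\cap\partial D$. If $r$ is small, then $Y$ is interior to the convex hull of $S$. Moreover, by the interior ball condition, at each point of $S\cap\partial D$ every direction making an angle of at least $90.5^\circ$ with the outer normal of $D$ points into the interior of this hull.

\emph{Step 3.} By (A) and (R), for small $\ve>0$ and then small $\ve'$ there is a net on $S\cup Y$ with weights $\lambda=\lambda_0+\ve\lambda_1+\ve'\lambda_*$. The determinant of $B_\lambda$ on $\mathfrak g/\mathfrak h$ is a polynomial in $\ve'$ with nonzero leading coefficient. So we can arrange that $\ker B_\lambda=\mathfrak h$.

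The functionals of the loaded vertices span $\mathfrak h^\perp$. After any small displacement of the vertices, a small change of the positive weights therefore restores balance, and (R) restores \eqref{eq}. So we may assume general position, in the following sense:
\begin{itemize}
\item no three points among the vertices and the origin are collinear;
\item if $N\ge3$, no four vertices are coplanar;
\item for loaded $a$, the line $x_a+\R G_a$ contains no other vertex.
\end{itemize}

\emph{Step 4.} For each loaded vertex $a$ in turn, choose two points $z_\pm$ in the interior of the convex hull such that the vectors $z_\pm-x_a$ have the directions required in (i). Step 2 makes this possible. General position can be preserved. Indeed, take $z_+$ generic. If $N\ge3$, the plane through $x_a$, $x_a+G_a$ and $z_+$ then contains no other vertex. Take $z_-$ generic in that plane. Add all these points by (A), with $\lambda'=0$ and with tensions so small that (ii) holds.

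If $N\ge3$, the net is now embedded. If $N=2$, we declare all crossing points to be unloaded vertices. Each of them lies on two non-parallel edges of the complete graph, so the net remains rigid.
\end{proof}

\subsection{Opening the angles}
Let $F_1,\dots,F_q$ be the edge forces at a vertex, and let $G$ be its load, possibly zero. A \emph{junction} of mesh $\tau$ for this vertex is a finite connected graph made of segments and rays, which meet only at common endpoints. It has positive tensions and is in equilibrium at every vertex. We also require:
\begin{enumerate}[(J1)]
\item The rays form $q$ bundles. The $i$-th bundle consists of $n_i=\lceil|F_i|/\tau\rceil$ rays, each exerting the force $F_i/n_i$. Its rays can be numbered so that their projections $o_j$ on $F_i^\perp$ have this property: the vectors $o_l-o_j$, $j<l$, are nonzero and lie within $10^\circ$ of a fixed reference vector.
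\item Each vertex is of one of two types. Either it has no load and has three edges (segments or rays) with mutual angles in $(60^\circ,180^\circ)$. Or its load is a positive fraction of $G\neq0$, and it has two non-parallel edges as in Proposition \ref{propnet}(ii). The loads add up to $G$.
\end{enumerate}

\begin{lemma}\label{lemjunction}
For all small $\tau$, every vertex of the net in Lemma \ref{lemrigid} has a junction of mesh $\tau$.
\end{lemma}

The proof is given in the Appendix.

Junctions of the same mesh at the vertices of an embedded graph can be \emph{joined} as follows. Shrink them by a factor $\ve$ and put them at the vertices. For each edge, number the two corresponding bundles so that their reference vectors have a nonnegative inner product. Replace the two $j$-th rays by the segment between their initial points. We call this segment a \emph{strand}.

For small $\ve$ the result is embedded. It stays embedded if, as $\ve\to0$, each junction is translated by $o(1)$ and its vertices are moved by $o(\ve)$. Indeed, at scale $\ve$ the picture near a vertex converges to its junction. Different bundles leave the vertex in different directions. Finally, the transversal separation of two strands of one bundle is
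\[
\ve\big((1-s)(o_l-o_j)+s(o_l'-o_j')+o(1)\big),\qquad 0\le s\le1,
\]
where the primes refer to the other end. By (J1) this is nonzero.

\begin{proof}[Proof of Proposition \ref{propnet}]
Take the net of Lemma \ref{lemrigid}, with vertices $x_v$ and weights $\lambda$, and join junctions of a common mesh. For a vertex $a$ of the new graph, let $v(a)$ be the old vertex from which it comes. Let $z_a^0$ be its position in the junction, and give it the fraction of the weight of $v(a)$ specified in (J2). Let $\sigma^0$ be the tensions given by the junctions.

Put $\bar x=(x_{v(a)})_a$. Let $\mathcal Z$ be the orthogonal complement of the displacements of $\bar x$ by Killing fields. We translate each junction so that its vertices have barycentre $0$. Then $z^0\in\mathcal Z$. Let $\Sigma$ be a small submanifold of the group of rigid motions, through the identity, whose tangent space there is complementary to $\mathfrak h$. Since $\bar x$ affinely spans $\R^N$, the map
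\[
(h,g,z)\mapsto hg(\bar x+\ve z),\qquad h\in H,\ g\in\Sigma,\ z\in\mathcal Z\text{ near }z^0,
\]
is a local diffeomorphism for small $\ve>0$.

Define $l_e^\ve(z)=\ve^{-1}(L_e(\bar x+\ve z)-L_e(\bar x))$. For an edge $ab$ inside a junction this is $|z_a-z_b|$. For a strand it is smooth up to $\ve=0$, and $l_e^0$ is linear. The Lagrange system for $\Phi$ on $\Sigma\times\mathcal Z$, with fixed lengths, can be written as
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\mathrm d_g\Phi(g(\bar x+\ve z))=0,\\
&\sum_a\lambda_a\nabla(W\circ g)(\bar x_a+\ve z_a)\cdot\mathrm dz_a+\sum_e\sigma_e\,\mathrm dl_e^\ve(z)=0\ \text{ on }\mathcal Z,\\
&l_e^\ve(z)=l_e^0(z^0)\ \text{ for all }e.
\end{aligned}\right.
\end{equation}
It is of class $C^1$ in $(\ve,g,z,\sigma)$. At $\ve=0$ it is solved by $(\mathrm{id},z^0,\sigma^0)$.

We claim that its Jacobian in $(g,z,\sigma)$ is invertible there. At $\ve=0$ the first equation involves only $g$, and its derivative is $B_\lambda$ on $\mathfrak g/\mathfrak h$, which is invertible. So it suffices to check the following two facts.

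First, the $\mathrm dl_e^0(z^0)$ are independent on $\mathcal Z$. They vanish on $\mathcal Z^\perp$, so a linear relation among them is a system of signed tensions which is in equilibrium without loads. By (J2), if such a system vanishes on one edge at a vertex, it vanishes on all edges there. It vanishes at every loaded vertex, since the two edges there are not parallel. Loaded vertices exist, because the extreme points of the convex hull of a net are loaded. By connectedness the relation is trivial.

Second, the nonnegative form $\sum_e\sigma_e^0D^2l_e^0(z^0)$ is definite on the common kernel of the $\mathrm dl_e^0(z^0)$ in $\mathcal Z$. A null vector in this kernel takes equal values at the two ends of every edge inside a junction. So it is constant on each junction. It thus defines a displacement of the rigid net which preserves all lengths to first order. Such a displacement comes from a Killing field, so it is zero in $\mathcal Z$.

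The implicit function theorem now solves \eqref{sys} for small $\ve>0$, with invertible Jacobian. The solution is an embedded net, and it satisfies (i) and (ii) because these conditions are open. Invertibility means that the $\mathrm dL_e$ are independent on $\Sigma\times\mathcal Z$, and that the critical point of $\Phi$ on $\{L=L^0\}$ is nondegenerate. Complete $L$ to coordinates $(y,L)$ on $\Sigma\times\mathcal Z$, and normalize the Hessian by a linear change of $y$. This gives (iii).
\end{proof}

\section{Proof of the theorems: variational reduction}\label{sec6}

Fix the net of Proposition \ref{propnet}. We shall choose small constants $r_0$, $\kappa$ and $\delta$, in this order, and then let $n\to\infty$. Put $\rho=\kappa^2$, take $\delta\ll\rho^4$, and set
\[
M=\Big\lceil\frac1{\rho\delta}\Big\rceil,\qquad k=\Big\lfloor\frac{\delta R}d\Big\rfloor,\qquad P=Mkm_0 .
\]
The number $P$ is our unit of force. It satisfies $\log P=-d+O(\log d)$. Below, the constants in $O(\rho)$, $O(\kappa)$, $O(\delta)$ and similar terms depend only on $W$ and the net.

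\subsection{The configuration space}
Let $h\in H$ and $|y_\pm|\le r_0$. We describe the configuration for $h=\mathrm{id}$. In general it is rotated by $h$.

\emph{Edges.} Orient each edge $e$ and replace it by a chain of $n_e=\lfloor RL_e^0/d\rfloor$ links. For each loaded vertex $a$ choose one of its edges $e$, and call \emph{heavy} the $\lceil2\rho n_e\rceil$ links of $e$ nearest to $a$. Each link has coordinates $s_\ell\in\R$ and $t_\ell\in\R^{N-1}$, subject to
\begin{equation}\label{box1}
|s_\ell-d|\le\epsilon d,\qquad |t_\ell|\le\kappa_\ell d,\qquad \sum_{\ell\in e}t_\ell=0 .
\end{equation}
Here $\kappa_\ell=10^{-2}$ for heavy links and $\kappa_\ell=\kappa$ for the others. Put
\[
\bar s_\ell=\sqrt{s_\ell^2-|t_\ell|^2},\qquad L_e=\frac1R\sum_{\ell\in e}\bar s_\ell=L_e^0+O(\rho),\qquad x=X(y,L).
\]
Place a bump at each point $Rx_a$, and let $q_\ell=A_e(y,L)(\bar s_\ell,t_\ell)$. Here $A_e$ is a smooth orthogonal matrix whose first column is the direction of the edge $e$ of $x$. The chain of $e$ then joins the two bumps at its ends.

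\emph{Columns.} For a loaded vertex $a$ let $M_a=\lfloor\lambda_aM\rfloor$. On the chosen edge, take as \emph{feet} the bumps numbered $\lfloor(1+i/M_a)\rho n_e\rfloor$ from $a$, for $0\le i<M_a$. To each foot attach a column. Its number of bumps is any prescribed integer in $[k,(1+\rho)k]$.

If the link $\ell$ of a column has $j$ bumps beyond it, put $d_\ell=\log(1/(jm_0))$. Its coordinates are subject to
\begin{equation}\label{box2}
|s_\ell-d_\ell|\le\epsilon d_\ell,\qquad |t_\ell|\le\sqrt\delta\,d_\ell .
\end{equation}
If the foot is at $Rz$, let $q_\ell=A(z)(\bar s_\ell,t_\ell)$. Here $A(z)$ is an orthogonal matrix of class $C^1$ near $x_a^0$, with first column $\nu(z)=-\nabla W(z)/|\nabla W(z)|$. Since $\sum_{j\le k'}\log(1/(jm_0))\le k'(1+\log(1/(k'm_0)))$, each column has length at most $3\delta R$.

By Proposition \ref{propnet}(iii), the map $(h,y,s,t)\mapsto Q$ is a local diffeomorphism into $(\R^N)^K$. Indeed, the positions of the vertices determine $(h,y,L)$ locally, and the link vectors then determine $(s,t)$. Also $K$ is comparable to $R/d$.

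\begin{lemma}
These configurations are admissible. Here $d_i=d$ on the edges, and for a bump in a column $d_i=d_\ell$, where $\ell$ is its link on the side of the foot.
\end{lemma}

\begin{proof}
Condition (C1) and the first part of (C2) are clear. Each chain is a Lipschitz graph over a line, with small slope.

Two chains with a common bump stay in cones, with vertex at that bump, which are separated by an angle of at least $60^\circ+c$. At unloaded vertices this follows from (i) of Proposition \ref{propnet}, since seen from such a vertex each chain is within an angle $O(\kappa)$ of its edge. At loaded vertices the two edges are almost opposite. At a foot, (ii) shows that the column makes an angle larger than $61^\circ$ with both halves of its edge.

Chains without a common bump are at distance at least $cR$. This needs proof only for two columns near the same vertex whose feet are within $7\delta R$. Project along the direction $\nu$ of the first column. Each column projects to within $O(\delta^{3/2})R$ of its foot. The projections of the feet are separated by at least a fixed multiple of $\rho R/M$, hence of $\rho^2\delta R$. Since $\delta\ll\rho^4$, the claim follows.

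These facts give (C3), and therefore \eqref{slow}. They also show that unlinked bumps are at distance at least $(1+2\theta)d$, for some $\theta>0$. Unlinked bumps of one chain are at distance at least $1.9d_i$. For bumps of different chains we have $d_i=d+o(|Q_i-Q_j|)$. The second part of (C2) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
We apply Lemma \ref{lembox} to $J$, with $z_+=(y_+,t)$ and $z_-=(y_-,s)$, where each $s_\ell$ is measured from the centre of its interval. No derivative in $h$ is needed. Since $W$ is invariant under $H$, it suffices to write the computations for $h=\mathrm{id}$.

\emph{Column variables.} Changing one link $q_\ell$ of a column translates the $j$ bumps beyond it. We have $|r_\ell|=o(e^{-d_\ell})=o(jm_0)$. So \eqref{dJ} gives
\begin{align*}
(jm_0)^{-1}\partial_{s_\ell}J&=e^{d_\ell}f_\ell-|\nabla W(z)|\,s_\ell/\bar s_\ell+O(\delta),\\
(jm_0)^{-1}\nabla_{t_\ell}J&=|\nabla W(z)|\,t_\ell/\bar s_\ell+O(\delta).
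\end{align*}
Since $\epsilon d_\ell\ge\sqrt d$, the term $e^{d_\ell}f_\ell$ tends to $\infty$ at the lower end of the interval in \eqref{box2}, and to $0$ at the upper end. So $\partial_{s_\ell}J$ is positive at the lower end and negative at the upper end. If $\delta$ is small, then $t_\ell\cdot\nabla_{t_\ell}J>0$ when $|t_\ell|=\sqrt\delta\,d_\ell$. These are the required signs.

\emph{The other variables.} Now keep the column variables fixed. A bump in a column with foot $Q_f$ moves by $(I+O(\delta))\,\mathrm dQ_f$. For the links of the column, $\mathrm ds_\ell=0$ and $\sum|\mathrm dq_\ell|=O(\delta)|\mathrm dQ_f|$. So a column near the vertex $a$ contributes
\[
M^{-1}\big(\nabla W(x_a)+O(\rho)\big)\cdot\mathrm dQ_f
\]
to $P^{-1}\mathrm dJ$. The weights of all the bumps on the edges, divided by $P$, add up in absolute value to $O(R/(dMk))=O(\rho)$. On the edges, $|r_\ell|=o(P)$.

Write the displacement of each bump on an edge as $R\,\mathrm dx_a$ plus a sum of terms $\pm\mathrm dq_\ell$, where $a$ is the nearer end of the edge. For a foot, only heavy links occur in this sum. We obtain
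\begin{equation}\label{dJ2}
\frac{\mathrm dJ}P=\sum_\ell\frac{f_\ell}P\,\mathrm ds_\ell+R\sum_a\big(\lambda_a\nabla W(x_a)+O(\rho)\big)\cdot\mathrm dx_a+\sum_\ell v_\ell\cdot\mathrm dq_\ell ,
\end{equation}
where $\ell$ runs over the links of the edges. Here $|v_\ell|\le2\cdot10^{-3}\sigma_e$ for the heavy links of $e$, by Proposition \ref{propnet}(ii), and $|v_\ell|=O(\rho)$ for the others.

The heavy links form a fraction $O(\rho)$ of all links, so $\sum_\ell|v_\ell|s_\ell=O(\rho)R$. The variation of the matrices $A_e$ therefore contributes only $O(\rho)R(|\mathrm dy|+|\mathrm dL|)$ to the last sum in \eqref{dJ2}. Write $A_e^{-1}v_\ell=(v_\ell',v_\ell'')\in\R\times\R^{N-1}$, and recall that $R\,\mathrm dL_e=\sum_{\ell\in e}\mathrm d\bar s_\ell$. Then
\begin{equation}\label{dJ3}
\begin{aligned}
\frac{\mathrm dJ}P={}&R\big(\nabla_y\varphi(y,L^0)+O(\rho)\big)\cdot\mathrm dy\\
&+\sum_e\sum_{\ell\in e}\Big(\frac{f_\ell}P\,\mathrm ds_\ell-(\tilde\sigma_e-v_\ell')\frac{s_\ell\,\mathrm ds_\ell-t_\ell\cdot\mathrm dt_\ell}{\bar s_\ell}+v_\ell''\cdot\mathrm dt_\ell\Big).
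\end{aligned}
\end{equation}
The number $\tilde\sigma_e=-\partial_{L_e}\varphi(y,L)+O(\rho)$ is the same for all links of $e$. It lies in $[\sigma_e/2,2\sigma_e]$.

We read off the signs from \eqref{dJ3}. If $r_0$ and then $\kappa$ are small, Proposition \ref{propnet}(iii) gives $\pm y_\pm\cdot\nabla_{y_\pm}J>0$ when $|y_\pm|=r_0$.

The quotient $f_\ell/P$ tends to $\infty$ at $s_\ell=(1-\epsilon)d$ and to $0$ at $s_\ell=(1+\epsilon)d$. So $\partial_{s_\ell}J$ has the required signs.

On the subspace $\sum_{\ell\in e}t_\ell=0$, the gradient of $J/P$ has components $g_\ell-\bar g_e$, where
\[
g_\ell=(\tilde\sigma_e-v_\ell')\,t_\ell/\bar s_\ell+v_\ell''
\]
and $\bar g_e$ is the mean of $g_\ell$ over $e$. If $\ell$ is not heavy, then $g_\ell=\tilde\sigma_et_\ell/d+O(\kappa^2)$. For heavy links the difference $g_\ell-\tilde\sigma_et_\ell/d$ is bounded. Since $\sum_{\ell\in e} t_\ell=0$, it follows that $\bar g_e=O(\kappa^2)$. Thus, when $|t_\ell|=\kappa_\ell d$,
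\[
\frac{t_\ell}{|t_\ell|}\cdot(g_\ell-\bar g_e)\ge
\begin{cases}
\frac12\sigma_e\kappa-O(\kappa^2)&\text{if $\ell$ is not heavy},\\
4\cdot10^{-3}\sigma_e-2\cdot10^{-3}\sigma_e-O(\kappa^2)&\text{if $\ell$ is heavy}.
\end{cases}
\]
Both bounds are positive for small $\kappa$.

By Lemma \ref{lembox} and Proposition \ref{propJ}, we get a solution of the form \eqref{form} for every choice of the numbers of bumps in the columns.

It remains to count. The solution determines the set $\{Q_i\}$ up to $o(1)$. By (C2) it therefore determines the graph of links, in which the columns are the maximal paths with a free end. So congruent solutions have the same unordered list of column sizes. With $M'=\sum_aM_a$ columns we obtain at least $\lfloor\rho k\rfloor^{M'}/M'!$ non-congruent solutions. We have $k\ge\sqrt R$ for large $n$, and $M'>2\alpha$ if $\delta$ is small. This proves Theorem \ref{thm3}, and with it Theorem \ref{thm1}.\qed

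\subsection{Proof of Theorem \ref{thm2}}
Let $v=V-1$ and $\omega(r)=r\max_{|x|=r}|\nabla V|$. Annuli are connected because $N\ge2$. So \eqref{reg} and Gronwall's inequality show that $\nabla V\ne0$ near infinity and that
\begin{equation}\label{harnack}
c\,\omega(r)/r\le|\nabla V(x)|\le C\omega(r)/r\quad\text{for }r/4\le|x|\le4r .
\end{equation}
Thus (T1) holds, (T2) holds for $k\le3$ with $V_0=V$, and $\omega(r)\ge r^{-C}$.

Suppose first that $v(x)\le0$ at points with $r=|x|$ arbitrarily large. Follow the descending gradient line from such a point for a length $r/2$, and call its endpoint $z$. By \eqref{harnack}, $v\le-c\,\omega(r)$ on a ball of radius $cr$ about $z$. Hence $\int v\,w^2(\cdot-z)<0$ for large $r$. It follows that the infimum of
\[
\int\big(|\nabla u|^2+Vu^2\big)\Big/\|u\|_{L^{p+1}}^2
\]
is strictly smaller than the corresponding infimum for $V\equiv1$. Under this condition the infimum is attained \cite{Li}, and a multiple of a nonnegative minimizer solves \eqref{P}.

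Otherwise $v>0$ for $|x|\ge r_1$, with $r_1$ large. Let
\[
\overline v(r)=\max_{|x|\ge r}v,\qquad \underline v(r)=\min_{r_1\le|x|\le r}v .
\]
Since $v\to0$ and $v$ has no critical points there, both are attained on $|x|=r$ when $r$ is large. Following gradient lines from the extremal points and using \eqref{harnack}, we get
\[
\overline v(r/2)\ge\overline v(r)+c\,\omega(r),\quad \underline v(2r)\le\underline v(r)-c\,\omega(r),\quad \overline v(r)-\underline v(r)\le C\omega(r).
\]
Fix an integer $j\ge2C/c$. Let $\omega_i=\omega(2^ir)$, and let $\omega_l$ be the smallest of $\omega_0,\dots,\omega_j$. We use the second inequality at the radii below $2^lr$, the third at $2^lr$, and the first at the radii above it. This gives
\[
\underline v(r)-\overline v(2^jr)\ge c\sum_{i\ne l}\omega_i-C\omega_l\ge\frac c2\sum_{i\ne l}\omega_i\ge\frac c2\,\omega(r).
\]
So (T3) holds with $\Lambda=2^j$, after $\omega$ is multiplied by a constant.

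The limit $W$ in Lemma \ref{lemW} is now of class $C^2$, and by \eqref{harnack} it has no critical points. Sard's theorem is therefore not needed, and the proof of Theorem \ref{thm3} applies unchanged.\qed

\section{Generalizations and discussion}\label{sec7}

\subsection{The potential on bounded sets}
All the bumps lie in an annulus $cR\le|x|\le CR$. On any fixed bounded set, the construction uses only that $V$ is bounded above and below by positive constants. This is why no smallness condition appears. The dimension is used through $N\ge2$, which allows the net to go around the origin.

\subsection{Rough potentials}
The last link of a column carries the weight of a single bump, which is of order $\omega(R)/R$. Condition (T4) says that the rough part of $V$ exerts a smaller force than this. Our method therefore does not cover \eqref{WY} when $\sigma\le1$ and nothing is known about the oscillation of the remainder. For the same reason, it leaves Question \ref{q2} open for general $V$. Theorem \ref{thm2} shows that slow decay, anisotropy and size cannot by themselves produce a counterexample. A natural next step is the following.

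\begin{question}
Is $\mathcal S_V\ne\emptyset$ whenever $V$ satisfies \eqref{V} and $|x||\nabla V(x)|\to0$ as $|x|\to\infty$?
\end{question}

\section{Appendix: Triangulations and proof of Lemma \ref{lemjunction}}

We use Maxwell's reciprocal figures \cite{Ma}. Let $\Pi$ be a triangulated convex polygon. Call the triangulation \emph{regular} if there is a continuous function $\psi$, affine on each triangle, with a strictly convex bend across every interior side. Such a function is convex.

The \emph{dual graph} has a vertex $\nabla\psi|_T$ for each triangle $T$. The vertices of adjacent triangles are joined by a segment, which is normal to their common side. Each boundary side gives a ray along its outer normal. These segments and rays are the edges of the subdivision of the plane on whose cells the Legendre transform of $\psi$ is affine. So the dual graph is embedded.

Give each edge the length of the corresponding side as its tension. Then every vertex is in equilibrium, and the angles at $\nabla\psi|_T$ are the supplements of the angles of $T$. The rays which belong to one side of $\Pi$ are parallel, and they are ordered as the corresponding segments of that side.

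\begin{lemma}\label{lemplanar}
Consider a vertex in equilibrium whose forces have distinct directions and span a plane. Assume that either it has no load, or it has a load $G$ and exactly three edge forces $F_+,F_-,F'$, where $F_\pm$ are as in Lemma \ref{lemrigid}. Then it has a junction of mesh $\tau$ for all small $\tau$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the convex polygon with one side for each force $F$, including the load, of length $|F|/\tau$ and with outer normal $F/|F|$. Divide the side of each edge force into $\lceil|F|/\tau\rceil$ equal steps. Their length is at most $1$ and tends to $1$ as $\tau\to0$. The junction will be a dual graph, with all tensions multiplied by $\tau$.

\emph{Case 1: no load.} We need a regular triangulation with exactly these boundary vertices and with all angles less than $120^\circ$. We adapt Chew's argument \cite{Ch}.

At most two corners of $\Pi$ have an angle $A<60^\circ$. For each of them put $a=2\sin(A/2)<1$. Since $(2/\sqrt3)^2<\sqrt3$, we can fix $b\in(1/\sqrt3,1)$ outside the intervals $[a,2a/\sqrt3]$. The least integer $j$ with $ja>b$ then satisfies $ja<\sqrt3\,b$. This is clear for $j\le2$, and $ja\le\frac32b$ for $j\ge3$. Cut off each such corner along the segment joining the $j$-th division points of its two sides. We obtain a convex polygon $\Pi'$. For small $\tau$, its boundary vertices have mutual distances larger than $b$, and consecutive ones have distance less than $\sqrt3\,b$.

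Extend these vertices to a maximal subset of $\Pi'$ with mutual distances at least $b$. The new points are interior, and every point of $\Pi'$ is at distance less than $b$ from the set. Take a Delaunay triangulation of this set, defined by a small generic perturbation of the heights $|x|^2$. It is regular, and the open circumdisc of each triangle $T$ contains no vertex.

If the circumcentre of $T$ is in $\Pi'$, the circumradius is less than $b$. The sides of $T$ have length at least $b$, so all its angles exceed $30^\circ$ and hence are less than $120^\circ$. If the circumcentre is outside $\Pi'$, a segment from the interior of $T$ to the circumcentre crosses a boundary step. The line of this step cuts the disc in a chord contained in the step, and $T$ lies in the smaller cap. So all sides of $T$ have length in $[b,\sqrt3\,b)$, and again its angles are less than $120^\circ$.

In each removed corner, join corresponding division points of the two sides. This gives a triangle and a bounded number of quadrilaterals, with angles at most $90^\circ+A/2+o(1)<120^\circ$ as $\tau\to0$. Cut each quadrilateral by a diagonal. The new triangles can be attached one at a time, each along a single side. So $\psi$ extends with a convex bend at each step, and the triangulation of $\Pi$ is regular.

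\emph{Case 2: a load.} Now $\Pi$ is a quadrilateral. We call the side of $G$ its top. The adjacent sides are those of $F_\pm$, and the two top angles lie in $(89^\circ,90^\circ)$. Let $\mathsf q_0$ and $\mathsf q_l$ be the first division points below the top on these sides, where $l=\lceil|\mathsf q_0-\mathsf q_l|\rceil$. Divide the segment between them into $l$ equal steps by points $\mathsf q_i$. Triangulate the part of $\Pi$ below this segment as in Case 1.

Let $\mathsf p_i$ be the orthogonal projection on the top of the midpoint of $\mathsf q_{i-1}\mathsf q_i$. Add the triangles $\mathsf q_{i-1}\mathsf q_i\mathsf p_i$, which are acute. Fill each remaining gap with a fan of triangles with apex $\mathsf q_i$ and with bases on the top of length less than $10^{-4}$. For small $\tau$, the other sides of the fan triangles have length at least $0.9$. They make angles less than $27^\circ$ with the normal of the top, because $\arctan(1/(2\cos1^\circ))<27^\circ$.

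The new triangles form a chain from left to right. To extend $\psi$ we must choose their dual vertices. Consecutive ones must differ by a positive multiple of the normal of the common side, and the vertex of $\mathsf q_{i-1}\mathsf q_i\mathsf p_i$ must lie on the open ray dual to $\mathsf q_{i-1}\mathsf q_i$. These rays are parallel and ordered, and all the normals cross them in the same sense. So such a polygonal line exists if we start far enough along the rays. Hence the whole triangulation is regular.

Finally, delete the rays dual to the top and regard their forces as loads. The vertices dual to the fan triangles are then of the second type in (J2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemjunction}]
Start with the star of rays from the origin along the edge forces $F_1,\dots,F_q$. We first reduce to vertices of the kind treated in Lemma \ref{lemplanar}.

If $G\ne0$, move the load and the two rays $F_\pm$ to the point $G+F_++F_-$. Join this point to the origin by an edge of tension $|G+F_++F_-|$. By Lemma \ref{lemrigid}(ii), the new edge lies on no ray. The moved rays can meet the others only at simple crossings.

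As long as the origin has more than three edges, take two of them, with forces $F$ and $\tilde F$, which make the smallest angle. Translate the two corresponding branches of the tree by a small positive multiple of $F+\tilde F$, and insert an edge of tension $|F+\tilde F|$. By minimality, the cone spanned by $F$ and $\tilde F$ contains no other edge direction. So the directions at the origin stay distinct, and no new intersections appear.

At the end, declare the remaining crossings to be vertices. We obtain an embedded graph in equilibrium, with rays exerting the forces $F_1,\dots,F_q$. Lemma \ref{lemplanar} applies at each of its vertices.

Join the resulting planar junctions at a small scale $\ve$, keeping all tensions. The strands deviate by $O(\ve)$ from the directions of the rays they replace. So the vertices have residual forces $O(\ve)$, whose sum is zero. We remove them by keeping the ratios of tension to length fixed, as in Tutte's spring method \cite{Tu}. If the vertices are displaced by $z_a$, the force of the segment $ab$ then changes by
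\[
(\sigma_{ab}/L_{ab})(z_b-z_a).
\]
The loads and the forces of the remaining rays are kept fixed. Equilibrium becomes a linear system for a weighted Laplacian on a connected graph. It is solvable because the residual forces add up to zero.

Each component of this system describes an electrical network, in which the current through an edge is at most the total strength of the sources. So the forces change by $O(\ve)$. Consequently $z_b-z_a=O(\ve)$ along strands, and $z_b-z_a=O(\ve^2)$ inside each planar junction. For small $\ve$, the corrected graph is therefore embedded and satisfies (J1) and (J2).
\end{proof}

\end{document}
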